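\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}

\makeatletter
\renewcommand\subsection{\@startsection{subsection}{2}%
  \z@{.5\linespacing\@plus.7\linespacing}{-.5em}%
  {\normalfont\scshape}}
\makeatother

\renewcommand{\le}{\leqslant}
\renewcommand{\ge}{\geqslant}
\newcommand{\sm}{\setminus}
\newcommand{\FF}{\mathcal F}
\newcommand{\one}{\mathbf 1}
\newcommand{\cov}{\operatorname{cov}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\rk}{\operatorname{rk}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\newcommand{\norm}[1]{\lVert #1\rVert}
\newcommand{\abs}[1]{\lvert #1\rvert}

\begin{document}
\title{Negatively dependent rounding in matroids}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
A random set has weak negative regression if the presence of each element
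is nonpositively correlated with every increasing function of the other
elements. We prove that every point in the base polytope of every matroid
is the marginal vector of a random base with this property, and we
determine all set systems that can be rounded in this way. The random base
comes from a positive solution of a system of linear equations, and it can
be sampled approximately in polynomial time. A second linear system shows
that negative correlation cannot always be made to survive conditioning.
As an application, every matroid has an optimal online contention
resolution scheme that does not need to know the order of arrivals.
\end{abstract}

\maketitle

\section{Motivation}

In the terminology of Joag-Dev and Proschan~\cite{JDP83}, a random subset
$X$ of a finite set $N$ is \emph{negatively associated} if
\begin{equation}\label{na}
   \cov\big(\varphi(X\cap S),\,\psi(X\sm S)\big)\le 0
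\end{equation}
for all subsets $S$ of $N$ and all increasing real functions
$\varphi,\psi$ on sets. (Throughout, `increasing' means nondecreasing
with respect to inclusion. We write $A+e$ for $A\cup\{e\}$, $A-e$ for
$A\sm\{e\}$, $\one_A$ for the characteristic vector of $A$, and $X_e$ for
the indicator of $e\in X$.)

Such random sets are in demand as a means of rounding fractional solutions
of combinatorial problems. Given a nonempty family $\FF$ of subsets of $N$,
let $P(\FF)$ denote the convex hull of the vectors $\one_A$ with
$A\in\FF$. A \emph{rounding} of a point $x$ of $P(\FF)$ is a random member
$X$ of $\FF$ such that $\Pr(e\in X)=x_e$ for all $e$. The central case is
the one where $\FF$ consists of the bases of a matroid.

If the bases of a matroid are the support of a strongly Rayleigh measure,
as spanning trees are, then every point has a negatively associated
rounding~\cite{FM92,BBL09}. For arbitrary matroids, much less is known.
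Chekuri, Vondr\'ak, and Zenklusen~\cite{CVZ10} showed that pipage rounding
and swap rounding satisfy
\begin{equation}\label{cyl}
   \Pr(S\subseteq X)\le\prod_{e\in S}x_e\,,\qquad
   \Pr(S\cap X=\emptyset)\le\prod_{e\in S}(1-x_e)
\end{equation}
for all $S$. Peres, Singh, and Vishnoi~\cite{PSV17} announced negatively
associated roundings for all matroids. A gap in their argument was later
reported (see~\cite{QS22}), and to our knowledge the claim has been neither
repaired nor refuted.

Qiu and Singla~\cite{QS22} singled out the case of~\eqref{na} where $S$
has one element: $X$ has \emph{weak negative regression} if
\begin{equation}\label{wnr}
   \cov\big(X_e,\,\psi(X-e)\big)\le 0
   \quad\text{for all $e$ in $N$ and all increasing $\psi$.}
\end{equation}
This property implies~\eqref{cyl}. It is also what is needed for their
results on submodular optimization and for the concentration inequalities
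of~\cite{DLLSV23}, where it goes by the name of $1$-negative association.
The scope of these results depends on a question that, as far as we know,
has remained open even for matroids:
\begin{center}
\fbox{\emph{Which families can be rounded with weak negative regression?}}
\end{center}
We answer it here. The corresponding question for full negative
association is not settled by this paper.

\medskip

Our method has a parallel in the work of Chv\'atal, Mat\'u\v s, and
Zw\'ol\v s~\cite{CMZ16} on conjunctive forks. To find out whether some
probability space displays a prescribed pattern of independences and
covariance signs, they replace the probabilistic conditions by a system of
linear equations with positive unknowns indexed by pairs. A positive
solution is turned into a probability space. In the other direction,
conditional independence yields multiplicative identities whose logarithms
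are linear equations. The first direction resembles our construction of roundings
and the second our proof that stronger ones do not exist. Our linear systems
differ from theirs, and no theorem of~\cite{CMZ16} is invoked.

\section{The main result}

Call members $A,B$ of $\FF$ \emph{adjacent}, in symbols $A\sim B$, if
$\one_A$ and $\one_B$ are the ends of an edge of $P(\FF)$. Call $\FF$ a
\emph{generalized matroid} if
\begin{equation}\label{gm}
   A\sim B\;\;\Rightarrow\;\;\abs{A\sm B}\le1
   \text{ and }\abs{B\sm A}\le1\,.
\end{equation}
(Of the several equivalent definitions of this notion, this is the one
that suits us.) The bases of any matroid form a generalized
matroid~\cite{GGMS87}, and so do its independent
sets~\cite[Chapter~40]{Sch03}.

\begin{thm}\label{T:main}
Every point of $P(\FF)$ has a rounding with weak negative regression if
and only if $\FF$ is a generalized matroid. In particular, every point in
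the base polytope of every matroid has such a rounding.
\end{thm}

For matroids, the rounding that we construct can be sampled approximately
in polynomial time (Proposition~\ref{P:sample}).

Call $X$ \emph{conditionally negatively correlated} if every two distinct
indicators $X_e,X_f$ have nonpositive covariance given any event
$K\subseteq X\subseteq K'$ of positive probability. This property follows
from negative regression in the sense of~\cite{DR98}, from conditional
negative association, and from the Rayleigh property (see~\cite{KN10}).
Our second result shows that none of these can replace weak negative
regression in Theorem~\ref{T:main}.

\begin{thm}\label{T:cond}
There is a matroid on eight elements whose base polytope contains a point
with no conditionally negatively correlated rounding.
\end{thm}

Our third result is an application; its terms are defined in
Section~\ref{S:ocrs}.

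\begin{thm}\label{T:ocrs}
For every matroid and every point in the convex hull of its independent
sets, there is a $\frac12$-selectable online contention resolution scheme
that needs no advance knowledge of the order of arrivals.
\end{thm}

The two parts of Theorem~\ref{T:main} are proved in
Sections~\ref{S:onlyif} and~\ref{S:if}. Theorem~\ref{T:cond} is the subject
of Section~\ref{S:cond} and Theorem~\ref{T:ocrs} that of
Section~\ref{S:ocrs}. Section~\ref{S:disc} places the proofs in the context
of earlier work.

\section{Proof of the `only if' part}\label{S:onlyif}

This part is easy, and we claim no novelty for it. Suppose that $A\sim B$
and that $A\sm B$ contains distinct elements $e,f$. An edge of $P(\FF)$ is
a face that contains no zero-one points other than its ends. Hence the only
rounding of $\frac12(\one_A+\one_B)$ takes each of the values $A,B$ with
probability $\frac12$. This rounding has $\cov(X_e,X_f)=\frac14$, contrary
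to~\eqref{wnr}.

\section{Proof of the `if' part}\label{S:if}

\subsection{The idea of the proof}
With the marginals fixed, \eqref{wnr} is a collection of linear
inequalities in the probabilities $p_A=\Pr(X=A)$, one for each $e$ and
each $\psi$. We enforce all of them at once by adding an unknown
$c_{\{A,B\}}$ for each pair of adjacent sets. Call the pair $(\FF,x)$
\emph{solvable} if the linear system
\begin{equation}\label{system}
   \sum_{B:\,B\sim A}c_{\{A,B\}}\,(\one_B-\one_A)\;=\;p_A\,(x-\one_A)
   \qquad\text{for all $A$ in $\FF$}
\end{equation}
has a solution in which every $p_A$ and every $c_{\{A,B\}}$ is positive.
We show that such a solution yields the required rounding, and then we
write a solution down.

\subsection{From a solution to a rounding}

\begin{lem}\label{L:round}
If $\FF$ is a generalized matroid and $(\FF,x)$ is solvable, then $x$ has
a rounding with weak negative regression.
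\end{lem}

\begin{proof}
System~\eqref{system} is homogeneous, so it has a positive solution with
$\sum_A p_A=1$. Let $X$ take each value $A$ with probability $p_A$. Given
a real function $h$ on $\FF$, multiply~\eqref{system} by $-h(A)$, sum over
$A$, and combine the two terms that come from each adjacent pair. The
result is
\begin{multline}\label{parts}
   \sum_{A\in\FF}p_A\,h(A)\,(\one_A-x)=\\
   \sum_{\{A,B\}:\,A\sim B}c_{\{A,B\}}\,\big(h(B)-h(A)\big)\,(\one_B-\one_A)\,.
\end{multline}
With $h$ identically $1$, this shows that $X$ is a rounding of $x$.

Now fix an element $e$ and an increasing function $\psi$, and set
$h(A)=\psi(A-e)$. Coordinate $e$ of~\eqref{parts} reads
\[
   \cov\big(X_e,\psi(X-e)\big)=
   \sum c_{\{A,B\}}\,\big(\psi(B-e)-\psi(A)\big)\,,
\]
where the sum runs over the adjacent pairs with $e\in B\sm A$. For each
such pair, \eqref{gm} gives $B\sm A=\{e\}$, and so $B-e\subseteq A$.
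Therefore no term of the sum is positive.
\end{proof}

\subsection{Solving the system}
The next lemma holds for every family $\FF$. In a different guise, it is a
known fact of convex geometry \cite{JSWD05,Izm10}; see
Section~\ref{S:disc}.

\begin{lem}\label{L:solve}
If $x$ lies in the relative interior of $P(\FF)$, then $(\FF,x)$ is
solvable.
\end{lem}

\begin{proof}
Let $L$ be the linear space such that $x+L$ is the affine hull of
$P(\FF)$, and let $d$ be its dimension. If $d=0$, then $\FF$ has a single
member $A$, we have $x=\one_A$, and $p_A=1$ is a solution. Assume that
$d\ge1$. For $\theta$ in $L$, write
\[
   g(\theta)=\max_{A\in\FF}\,\ip{\theta}{\one_A-x}\,.
\]
Within $x+L$, the polytope $P(\FF)$ contains a ball of some positive radius
$\rho$ centred at $x$, and so
\begin{equation}\label{decay}
   g(\theta)\ge\rho\,\norm{\theta}\qquad\text{for all $\theta$ in $L$.}
\end{equation}
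Every $\one_A$ with $A\in\FF$ is a vertex of $P(\FF)$. Its normal cone,
\[
   C_A=\{\theta\in L\colon g(\theta)=\ip{\theta}{\one_A-x}\}\,,
\]
has dimension $d$. The facets of $C_A$ are the cones $C_A\cap C_B$ with
$B\sim A$, and the outer unit normal to $C_A$ on the facet $C_A\cap C_B$ is
$(\one_B-\one_A)/\norm{\one_B-\one_A}$. Set
\begin{align}
   p_A&=\int_{C_A}\exp(-g(\theta))\,d\theta\,,\label{pdef}\\
   c_{\{A,B\}}&=\frac1{\norm{\one_B-\one_A}}
      \int_{C_A\cap C_B}\exp(-g(\theta))\,d\theta\,.\nonumber
\end{align}
The first integral is with respect to Lebesgue measure of dimension $d$,
and the second with respect to that of dimension $d-1$ (a unit mass at the
origin when $d=1$). All these numbers are positive; by~\eqref{decay}, they
are finite.

In the interior of $C_A$, the gradient of $\exp(-g)$ within $L$ equals
$\exp(-g)\,(x-\one_A)$. By the divergence theorem, the integral of this
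gradient over $C_A$ equals the integral, over the boundary of $C_A$, of
$\exp(-g)$ times the outer unit normal. (Apply the theorem to the
intersection of $C_A$ with a ball of radius $R$. By~\eqref{decay}, the
contribution of the sphere vanishes as $R\to\infty$.) The former integral
is the right-hand side of~\eqref{system} and the latter is its left-hand
side.
\end{proof}

\subsection{The proof}
Consider a generalized matroid $\FF$ and a point $x$ of $P(\FF)$. Let $Q$
be the face of $P(\FF)$ that contains $x$ in its relative interior, and let
$\FF'$ consist of the members $A$ of $\FF$ with $\one_A\in Q$. Then
$P(\FF')=Q$. As edges of $Q$ are edges of $P(\FF)$, the family $\FF'$ is a
generalized matroid. By Lemma~\ref{L:solve}, the pair $(\FF',x)$ is
solvable, and so Lemma~\ref{L:round} provides the rounding. \qed

\subsection{Sampling}
We work in the model customary for sampling from convex bodies, with exact
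arithmetic on real numbers. We use the following result of Kannan, Lov\'asz,
and Simonovits~\cite{KLS97}. Suppose that a $d$-dimensional convex body is
given by a membership oracle, contains the ball of radius $R_1$ about the
origin, and lies in the ball of radius $R_2$ about the origin. Then a point
whose distribution is within total variation distance $\delta$ of the
uniform distribution on the body can be generated in time polynomial in
$d$, $\log(R_2/R_1)$, and $1/\delta$.

\begin{prop}\label{P:sample}
Let a matroid on $n$ elements be given by an independence oracle, and let
$x$ be a rational point of its base polytope, with common denominator $q$.
The rounding of $x$ defined by~\eqref{pdef} can be sampled within total
variation distance $\delta$ in time polynomial in $n$, $\log q$, and
$1/\delta$.
\end{prop}

\begin{proof}
We rely on standard facts about matroid polytopes~\cite{Sch03}. The base
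polytope is defined by $y(N)=\rk(N)$ and the inequalities
$y(Z)\le\rk(Z)$ for $Z\subseteq N$. A maximal chain
$\emptyset=Z_0\subset\dots\subset Z_m=N$ of sets with $x(Z_i)=\rk(Z_i)$ can
be found in polynomial time by submodular minimization. The face $Q$ is
the base polytope of the direct sum of the minors determined by
consecutive members of this chain, and $L$ is given by the equations
$\theta(Z_i)=0$. If $L=\{0\}$, then there is nothing to do. Otherwise, for
any $\theta$ in $L$, the greedy algorithm computes $g(\theta)$ and a set
$A$ with $\theta\in C_A$.

Consider the convex body $H=\{\theta\in L\colon g(\theta)\le1\}$. Since $g$
is positively homogeneous,
\[
   p_A=\int_0^\infty\exp(-u)\,u^d\,\vol(H\cap C_A)\,du
      =d!\,\vol(H\cap C_A)\,.
\]
So the rounding is obtained by choosing $\theta$ uniformly in $H$ and
returning the (almost surely unique) $A$ with $\theta\in C_A$. Clearly
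$g(\theta)\le\sqrt n\,\norm\theta$. Every inequality $y(Z)\le\rk(Z)$ either
is tight on all of $x+L$ or has slack at least $1/q$ at $x$, and
so~\eqref{decay} holds with $\rho=1/(q\sqrt n)$. Hence the quoted result
applies to $H$ with $R_1=1/\sqrt n$ and $R_2=q\sqrt n$.
\end{proof}

\section{Conditioning}\label{S:cond}

\subsection{The matroid}
Let $t,z_1,z_2,z_3$ be a basis of the four-dimensional vector space over
the field $\{0,1\}$. Our matroid, known as $S_8$, consists of the vectors
\[
   t\,,\qquad s=z_1+z_2+z_3\,,\qquad
   y_i^\sigma=z_i+\sigma t\quad(i=1,2,3;\ \sigma=0,1)\,.
\]
Write $L_i=\{y_i^0,y_i^1\}$. From now on, $i,j,k$ stand for $1,2,3$ in any
order, and the $\sigma_i$ are added modulo $2$. There are $48$ bases. They
are listed below, along with names that will be used in
Lemma~\ref{L:linear}.
\[
\renewcommand{\arraystretch}{1.3}
\begin{array}{l|c|l}
\text{base}&\text{count}&\text{name}\\ \hline
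\{t,y_1^{\sigma_1},y_2^{\sigma_2},y_3^{\sigma_3}\}
   &8&a(\sigma_1,\sigma_2,\sigma_3)\\
\{s,y_1^{\sigma_1},y_2^{\sigma_2},y_3^{\sigma_3}\}
   \text{ with }\sigma_1+\sigma_2+\sigma_3=1
   &4&b(\sigma_1,\sigma_2,\sigma_3)\\
\{t,s,y_i^{\sigma_i},y_j^{\sigma_j}\}&12&u_k(\sigma_i,\sigma_j)\\
L_i\cup\{y_j^{\sigma_j},y_k^{\sigma_k}\}&12&v_i(\sigma_j,\sigma_k)\\
L_i\cup\{s,y_j^{\sigma_j}\}&12&w_{ij}(\sigma_j)
\end{array}
\]
Of these bases, $20$ contain $t$, $28$ contain $s$, and $12$ contain both.
Since $12\cdot48>20\cdot28$, we recover an observation of Seymour and
Welsh~\cite{SW75}:
\begin{equation}\label{sw}
   \text{if $X$ is a uniformly random base, then $\cov(X_t,X_s)>0$.}
\end{equation}

Let $x$ be the average of the $48$ characteristic vectors. Assume, for a
contradiction, that $x$ has a conditionally negatively correlated rounding
$X$, and write $p_A=\Pr(X=A)$. We will show that $X$ is uniform.

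\subsection{The support}
We need two published results.
\begin{itemize}
\item A conditionally negatively correlated random set of constant size is
negatively associated (Feder and Mihail~\cite{FM92}; see
\cite[Theorem~13]{KN10} and the comment that follows it).
\item If $M$ is a binary matroid, and $M'$ is a different matroid on the
same ground set whose bases are all bases of $M$, then there is a set $Z$
such that $\abs{A\cap Z}=\rk_M(Z)$ holds for all bases $A$ of $M'$ but not
for all bases $A$ of $M$. (Lucas~\cite{Luc75} proved that every maximal
such $M'$ has the form $M|Z\oplus M/Z$.)
\end{itemize}

\begin{lem}\label{L:support}
We have $p_A>0$ for all $48$ bases $A$.
\end{lem}

\begin{proof}
Consider bases $A,B$ of positive probability and an element $e$ of
$A\sm B$, and write $S=A-e$. The event $S\subseteq X$ is increasing in
$X\cap S$, the event $X\sm S\subseteq B$ is decreasing in $X\sm S$, and
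both have positive probability. As $X$ is negatively associated, their
conjunction has positive probability as well. This means that
$p_{A-e+f}>0$ for some $f$ in $B\sm A$. Hence the sets of positive
probability are the bases of a matroid $M'$.

If $M'\ne S_8$, then take the set $Z$ provided by the theorem of Lucas.
Averaging over $X$ gives $x(Z)=\rk(Z)$, whereas averaging over all $48$
bases gives $x(Z)<\rk(Z)$.
\end{proof}

\subsection{The logarithms}
By a \emph{square} $(K;\{e,e'\},\{f,f'\})$ we mean a two-element set $K$
along with four further elements such that $K+e+f$, $K+e+f'$, $K+e'+f$,
$K+e'+f'$ are bases, while $K+e+e'$ and $K+f+f'$ are not. Condition on the
event $K\subseteq X\subseteq K\cup\{e,e',f,f'\}$. Then $X_{e'}=1-X_e$ and
$X_{f'}=1-X_f$. In particular, the conditional covariances of $X_e$ with
$X_f$ and with $X_{f'}$ add up to zero. Neither is positive, and so both
vanish: $X_e$ and $X_f$ are conditionally independent. In terms of
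$\ell(A)=\ln p_A$, this says that
\begin{multline}\label{square}
   \ell(K+e+f)+\ell(K+e'+f')=\ell(K+e+f')+\ell(K+e'+f)\\
   \text{for all squares $(K;\{e,e'\},\{f,f'\})$.}
\end{multline}
Call a function on the bases \emph{linear} if it has the form
$A\mapsto\sum_{e\in A}\lambda(e)$. All linear functions
solve~\eqref{square}.

\begin{lem}\label{L:linear}
Every solution $\ell$ of~\eqref{square} is linear.
\end{lem}

\begin{proof}
Denote the values of $\ell$ by the names in the table.

{\sc Step 1.} The squares $(\{t,y_k^{\sigma_k}\};L_i,L_j)$ show that all
mixed second differences of $a$ vanish. So $a$ is a sum of three functions
of one variable each. After subtracting a linear function from $\ell$, we
may assume that $a$ is identically zero.

{\sc Step 2.} The squares $(\{t,s\};L_i,L_j)$ and $(L_i;L_j,L_k)$ show that
neither of the differences
\[
   \alpha=u_k(1,\sigma_j)-u_k(0,\sigma_j)\,,\qquad
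   \beta=v_i(\sigma_j,0)-v_i(\sigma_j,1)
\]
depends on $\sigma_j$. With $\sigma_k=\sigma_i+\sigma_j$, the square
\[
   \big(\{y_i^{\sigma_i},y_j^{\sigma_j}\};\;
        \{t,y_i^{\sigma_i+1}\},\;\{s,y_k^{\sigma_k}\}\big)
\]
gives
\begin{equation}\label{uvw}
   u_k(\sigma_i,\sigma_j)+v_i(\sigma_j,\sigma_i+\sigma_j)=w_{ij}(\sigma_j)\,.
\end{equation}
Subtract~\eqref{uvw} with $\sigma_i=0$ from~\eqref{uvw} with $\sigma_i=1$.
When $\sigma_j=0$, the result is $\alpha=\beta$; when $\sigma_j=1$, it is
$\alpha=-\beta$. So $\alpha=\beta=0$. Since this holds for every order of
$i,j,k$, each $u_k$ and each $v_i$ is a constant. Now~\eqref{uvw} reads
$w_{ij}=u_k+v_i$.

{\sc Step 3.} Write $\kappa_i=u_i+v_i$. When
$\sigma_1+\sigma_2+\sigma_3=0$, the square
\[
   \big(\{s,y_k^{\sigma_k}\};\;\{y_i^{\sigma_i},y_j^{\sigma_j}\},\;
        \{y_i^{\sigma_i+1},y_j^{\sigma_j+1}\}\big)
\]
involves the two bases named $w_{ik},w_{jk}$ and two bases of the second
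kind. These squares show that
\[
   b(\tau)+b(\tau')=w_{ik}+w_{jk}=\kappa_i+\kappa_j
\]
whenever arguments $\tau,\tau'$ of $b$ differ precisely in coordinates $i$
and $j$. For each choice of $\{i,j\}$, the four arguments of $b$ split into
two such pairs, and so the four values of $b$ add up to
$2(\kappa_i+\kappa_j)$. It follows that $\kappa_1,\kappa_2,\kappa_3$ have a
common value $\kappa$. Then every two of the four values of $b$ add up to
$2\kappa$, and so $b$ is identically $\kappa$.

{\sc Step 4.} We have found that $a=0$, $b=\kappa$, $u_k=\kappa-v_k$, and
$w_{ij}=\kappa-v_k+v_i$. With $m=(v_1+v_2+v_3)/4$, these are the values of
the linear function defined by
\[
   \lambda(t)=-m\,,\qquad\lambda(s)=\kappa-m\,,\qquad
   \lambda(y_i^0)=\lambda(y_i^1)=v_i-m\,.\qedhere
\]
\end{proof}

\subsection{The proof of Theorem~\ref{T:cond}}
By Lemmas~\ref{L:support} and~\ref{L:linear}, the function
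$A\mapsto\ln p_A$ is linear. Since $X$ has the same marginals as the
uniformly random base, this function has the same mean under both
distributions. Therefore
\[
   \sum_A\big(p_A-\tfrac1{48}\big)\big(\ln p_A-\ln\tfrac1{48}\big)=0\,.
\]
Each term is positive unless $p_A=\frac1{48}$. So $X$ is uniform, and
by~\eqref{sw} it is not conditionally negatively correlated. \qed

\section{Contention resolution}\label{S:ocrs}

Feldman, Svensson, and Zenklusen~\cite{FSZ16} introduced the following
problem. We are given a matroid $M$ on $N$ and a point $x$ in the convex
hull of its independent sets. Each element $e$ is \emph{active} with
probability $x_e$, independently of the others. The elements arrive one by
one, in an order fixed beforehand. When an element arrives, we learn
whether it is active, and we must accept or reject it for good. Only active
elements may be accepted, and the accepted set must be independent. A
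randomized rule for doing this is an \emph{online contention resolution
scheme}; it is \emph{$\gamma$-selectable} if it accepts each $e$ with
probability at least $\gamma x_e$.

No constant above $\frac12$ is possible, even when the order is known. In
the matroid of rank one on two elements, with
$x=(1-\varepsilon,\varepsilon)$, the second element can be accepted only if
the first is not, which forces $\gamma\le1-\gamma(1-\varepsilon)$. The
scheme of~\cite{FSZ16} achieves $\frac14$ without knowing the order, even
against a stronger adversary than ours. Lee and Singla~\cite{LS18} achieve
$\frac12$ when the order is known in advance. Aminian, Niazadeh, and
Nuti~\cite{ANN26} achieve $\frac12$ without knowing the order for the
matroids that they call weakly Rayleigh, and they point out that $S_8$ is
not one of these.

The resampling rule in the following proof is that of the stationary
schemes of~\cite{ANN26}. What we add is that weak negative regression
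suffices to run it, so that Theorem~\ref{T:main} makes it available for all
matroids.

\begin{proof}[Proof of Theorem~\ref{T:ocrs}]
Let $r$ be the rank of $M$, and let $D$ be a set of $r$ new elements. The
$r$-element subsets of $N\cup D$ that meet $N$ in an independent set are
the bases of a matroid $M'$. Writing $x$ as a convex combination of
independent sets and padding each of them with elements of $D$, we extend
$x$ to a point in the base polytope of $M'$. Let $X$ be a rounding of this
point with weak negative regression.

Delete each element of $X$ independently with probability $\frac12$, and
let $\nu$ be the distribution of the set that remains. As $\abs X=r$, we
have $\nu(T)=2^{-r}\Pr(T\subseteq X)$ for all $T$. Applying~\eqref{wnr} to
the indicator of containing $T$, we get
\begin{equation}\label{nu}
   \nu(T+e)\le x_e\,\nu(T)\qquad\text{whenever $e\in N\sm T$.}
\end{equation}

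The scheme maintains a set $S$, initially drawn from $\nu$. When an element
$e$ arrives, put $T=S-e$. If $e$ is active, then accept it with probability
\[
   \frac{\nu(T+e)}{x_e\,\big(\nu(T)+\nu(T+e)\big)}\,,
\]
which is at most $1$ by~\eqref{nu}. Replace $S$ by $T+e$ if $e$ is
accepted, and by $T$ otherwise.

The activity of $e$ is independent of everything that precedes its
arrival. So, given $T$, the new $S$ contains $e$ with probability
$\nu(T+e)/(\nu(T)+\nu(T+e))$, which is the conditional probability under
$\nu$. Hence $S$ has distribution $\nu$ after every step, whatever the
order. An element of $N$ that has arrived belongs to $S$ from then on if
and only if it was accepted. In the end, then, the accepted set is
$S\cap N$. This set is independent in $M$, and it contains each $e$ with
probability exactly $x_e/2$.
\end{proof}

We make no claim that this scheme runs in polynomial time.

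\section{Concluding remarks}\label{S:disc}

1. After normalization, the numbers~\eqref{pdef} are the \emph{Wachspress
coordinates} of $x$, defined for general polytopes by Warren~\cite{War96}
and expressed through volumes in the polar polytope in~\cite{JSWD05}. Up
to a common factor, the numbers $c_{\{A,B\}}$ are the off-diagonal entries
of the matrix studied by Izmestiev~\cite{Izm10}, and~\eqref{system} amounts
to Minkowski's relation among the facet normals of a polytope. The
connection between the two sets of numbers is also exploited by
Winter~\cite{Win24}. The contribution of Section~\ref{S:if} is the
recognition that these coordinates, read as probabilities, are negatively
dependent on matroid polytopes.

2. When $\FF$ consists of all $r$-element sets and all $x_e$ lie strictly
between $0$ and $1$, the integral~\eqref{pdef} is easy to evaluate. Split
$C_A$ according to which element of $A$ has the smallest coordinate, and
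translate $\theta$ so that this coordinate is zero. It follows that $p_A$
is proportional to
\[
   \Big(\sum_{e\in A}(1-x_e)\Big)\prod_{e\in A}\frac{x_e}{1-x_e}\,,
\]
which is the sampling design of Sampford~\cite{Sam67}. Our rounding may
thus be viewed as Sampford sampling for arbitrary matroids.

3. Linear systems like~\eqref{square} were used by Br\"and\'en and
Gonz\'alez D'Le\'on~\cite{BG10} to study the half-plane property, and
adapted in~\cite{ANN26} to show that no Rayleigh measure has the bases of
$S_8$ as its support. The Rayleigh property allows arbitrary external
fields, and these supply an equation even when one of $K+e+e'$ and $K+f+f'$
is a base. Conditioning alone does not supply those equations.
Lemma~\ref{L:linear} shows that in $S_8$ they are not needed.

4. Does every point in the base polytope of every matroid have a
negatively associated rounding? Theorem~\ref{T:main} gives all instances
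of~\eqref{na} in which $S$ is a single element. Theorem~\ref{T:cond} shows
that the remaining instances cannot be reached by the method of Feder and
Mihail, which needs negative correlation under conditioning. With the
marginals fixed, those instances are in general quadratic in the
probabilities rather than linear. We do not know the answer.

\end{document}
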